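\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\cc{{\mathbb C}}
\def\zz{{\mathbb Z}}
\def\rr{{\mathbb R}}
\def\aff{{\mathbb A}}
\def\DD{{\mathcal D}}
\def\GG{{\mathcal G}}
\def\MM{{\mathcal M}}
\def\OO{{\mathcal O}}
\def\RR{{\mathcal R}}
\def\Sc{{\mathcal S}}
\def\UU{{\mathcal U}}
\def\su{\subset}
\def\se{\setminus}
\def\stb{,\ldots ,}
\def\emp{\emptyset}
\def\De{\Delta}
\def\om{\omega}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\def\lan{\langle}
\def\ran{\rangle}
\def\TP{{\rm TP}}
\def\dv{{\rm div}\,}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{Addition theorems with overlapping variables and a characterization
of theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

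\begin{abstract}
Let $G=\rr^{d_1}\times \zz^{d_2}$ and $n\ge 2$. We determine all continuous
functions $f\colon G\to \cc$ such that $f(x_1+\ldots +x_n)$ is a finite sum of
products of functions of fewer than $n$ variables. The factors are arbitrary
functions, and their sets of variables may overlap. The solutions are exactly
the finite sums of functions $p\cdot e^q\cdot (\partial^\alpha \vt )\circ P$,
where $\vt$ is a theta function of an Abelian variety, and $p,q,P$ are
polynomials with $\deg q<n$ and $2\deg P<n$. The proof rests on an extension of
the hypergraph removal lemma to sums of products over an arbitrary field.
\end{abstract}

\section{Introduction and main results}
Let $V_1\stb V_n$ be nonempty sets, and let $K$ be a field. We say that
$F\colon V_1\times \ldots \times V_n\to K$ is {\it weakly decomposable of
order $k$} if
\begin{equation}\label{e1}
F=\sum_{i=1}^k u_{i1}\cdots u_{in},
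\end{equation}
where $u_{ij}$ does not depend on the variable $x_j$. Thus the weakly
decomposable functions are those that can be obtained from functions of fewer
variables by addition and multiplication. If each product is required to
consist of two factors with disjoint sets of variables, then we get the
{\it decomposable} functions studied by Shulman \cite{Sh}.

Shulman proved that {\it a continuous function $f$ on $\rr^d$ for which
$f(x_1+\ldots +x_n)$ is decomposable must be an exponential polynomial}
\cite[Corollary 8]{Sh}. The case $n=2$ is the classical theorem on the
Levi-Civita equation. Laczkovich \cite{L} showed that {\it on every commutative
topological semigroup with unit, the existence of such a decomposition for some
$n$ characterizes the generalized exponential polynomials.}

Both results depend on the disjointness of the sets of variables. For example,
$e^{(x+y+z)^2}$ is a product of three functions of two variables. The purpose of
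this paper is to solve the problem without the disjointness condition, for each
$n$, on $\rr^d$, on $\zz^d$ and on their products. We need the following
definitions.

{\it Throughout the paper $G=\rr^{d_1}\times \zz^{d_2}$ and $d=d_1+d_2$.}
A polynomial on $G$ is an ordinary polynomial in the $d$ coordinates, with
coefficients in $\cc$ or in a complex vector space. Let $B=V/\Ga$ be a complex
Abelian variety, where $V$ is a vector space and $\Ga$ is a lattice. A nonzero
meromorphic function $\vt$ on $V$ is a {\it theta function} if
$$\vt (z+\ga )=e^{\ell_\ga (z)}\vt (z)\qquad (\ga \in \Ga ),$$
where each $\ell_\ga$ is affine. The functions $e^{\ell_\ga}$ are the
{\it multipliers} of $\vt$. A {\it theta polynomial} on $G$ is a finite sum of
functions
\begin{equation}\label{e2}
p(x)\cdot e^{q(x)}\cdot (\partial^\alpha \vt )(P(x)),
\end{equation}
where $\vt$ is an entire theta function, $\partial^\alpha$ is a partial
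derivative of any order, and $p,q\colon G\to \cc$ and $P\colon G\to V$ are
polynomials. We denote by $\TP_n$ the set of finite sums of functions
\eqref{e2} with
$$\deg q<n\quad \text{and}\quad 2\deg P<n.$$
For $n\ge 2$ this is a translation invariant algebra. It contains the indicator
function of each coset of each subgroup $mG$, where $m$ is a positive integer.

\begin{theorem}\label{t1}
Let $n\ge 2$, and let $f\colon G\to \cc$ be continuous. Then the following two
conditions are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $f(x_1+\ldots +x_n)$ is weakly decomposable.
\item $f\in \TP_n$.
\end{enumerate}
\end{theorem}

The elements of $\TP_2$ are the exponential polynomials. For $n=3$ the theorem
says that the continuous solutions $f$ of
$$f(x+y+z)=\sum_{i=1}^k u_i(x,y)\, v_i(y,z)\, w_i(x,z)$$
are the sums of derivatives of entire theta functions of affine arguments, with
polynomial coefficients. The theorem also shows that on $\rr^d$ every solution
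of (i) extends to an entire function of order at most $n-1$, although nothing is
assumed about the factors. On $\zz^d$ there is no regularity assumption at all.

Theta functions have been studied as solutions of several nonlinear functional
equations, in which a product of values of the unknown function has finite rank;
see Bonk \cite{Bo}, Buchstaber and Krichever \cite{BK}, and Illarionov
\cite{I}. We are not aware of an earlier solution of (i) for any $n\ge 3$.
Theorem \ref{t1} also applies to the quotients of $G$, in particular to finitely
generated Abelian groups, by lifting $f$ to $G$. For other Abelian groups it
describes the restrictions of $f$ to finitely generated subgroups. We do not
determine the global form of $f$ in that generality.

The implication (ii)$\Longrightarrow$(i) is a consequence of the classical
theorem of the cube.

\begin{theorem}\label{t2}
If $n\ge 2$ and $f\in \TP_n$, then $f(x_1+\ldots +x_n)$ is weakly decomposable.
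\end{theorem}

\begin{proof}
The statement is clear for the factors $p$ and $e^q$ in \eqref{e2}. We can write
$P(x_1+\ldots +x_n)=y_1+\ldots +y_M$, where each $y_i$ depends on at most
$\deg P$ of the variables. Since $2\deg P<n$, it suffices to express
$(\partial^\alpha \vt )(y_1+\ldots +y_M)$ as a sum of products of functions of
$y_i$ and of $y_i+y_j$.

Cover $B$ by finitely many affine open sets $O_\nu$ such that, for each $\nu$,
there is a theta function $\vt_\nu$ with the same multipliers as $\vt$ and
without zeros or poles over $O_\nu$. Choose indices $\nu_i$ and $\nu_{ij}$. The
function
$$\vt (y_1+\ldots +y_M)\prod_i \vt_{\nu_i}(y_i)^{M-2}
\prod_{i<j}\vt_{\nu_{ij}}(y_i+y_j)^{-1}$$
is $\Ga$-periodic in each variable. Hence it is a regular function on
$$O=\{ y\in B^M\colon y_i\in O_{\nu_i},\ y_i+y_j\in O_{\nu_{ij}}\} .$$
The map $y\mapsto (y_i,y_i+y_j)$ embeds $O$ as a closed subvariety in
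$\prod O_{\nu_i}\times \prod O_{\nu_{ij}}$. Therefore, over $O$, the function
$\vt (y_1+\ldots +y_M)$ is a finite sum of products of holomorphic functions of
$y_i$ and of $y_i+y_j$. Differentiating with respect to $y_1$, we get the same
for $\partial^\alpha \vt$. Finally, partition $B$ into finitely many subsets of
the sets $O_\nu$, and patch these formulas together using the indicator
functions of the parts.
\end{proof}

The rest of the paper is devoted to the converse.

\begin{theorem}\label{t3}
If $n\ge 2$, $f\colon G\to \cc$ is continuous and $f(x_1+\ldots +x_n)$ is weakly
decomposable, then $f\in \TP_n$.
\end{theorem}

The first difficulty is to exclude solutions with small support, such as the
indicator function of $\{ 0\}$ in $\zz$. This function is the limit, as
$t\to 0$, of the solutions $t^{x^2}$, for which $n=3$ and $k=1$. Thus it cannot
be excluded by any polynomial identity satisfied by all solutions of given
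order. We use the following result instead. We write $[n]=\{ 1\stb n\}$,
$\hat\jmath =[n]\se \{ j\}$, and $x_S=(x_i)_{i\in S}$.

\begin{theorem}\label{t4}
For every $n\ge 2$, $k\ge 1$ and $\ep >0$ there is a $\delta >0$ with the
following property. Let $K$ be a field, let $V_1\stb V_n$ be finite, and let
$F\colon \prod V_i\to K$ be weakly decomposable of order $k$. If the support of
$F$ has density at most $\delta$, then there are sets
$Z_j\su \prod_{i\ne j}V_i$ of density less than $\ep$ such that $F(x)=0$
whenever $x_{\hat\jmath}\notin Z_j$ for every $j$.
\end{theorem}

The case $k=1$ is the hypergraph removal lemma for simplices, due to Gowers
\cite{G} and to Nagle, R\"odl, Schacht and Skokan \cite{NRS,RS}; see \cite{T1}
for the partite form. We shall use this case in the proof.

We prove Theorem \ref{t4} in Section 2. In Section 3 we deduce that the
solutions generate fields, and that these fields are built up by commutative
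algebraic groups. In Section 4 we show that such extensions do not lead out of
the field of theta polynomials. Theorem \ref{t3} is proved in Section 5.

\section{Proof of Theorem \ref{t4}}
We use ultraproducts and the Fubini theorem for Loeb measures as in \cite{ES},
and random sampling in the spirit of \cite{T2}.

Suppose that the theorem fails for some $n,k,\ep$, and take an ultraproduct of
counterexamples with $\delta =1/\nu$ $(\nu =1,2,\ldots )$. We obtain a field
$K$, sets $V_i$ and internal functions $u_{ij}$ such that the function
\eqref{e1} vanishes almost everywhere. It suffices to find suitable internal
sets $Z_j$ of Loeb measure less than $\ep$.

Let $x,z^1,z^2,\ldots$ be independent random points of $\prod V_i$. (They can be
realized as coordinates on the ultraproduct of the $\nu$-th powers of the finite
product sets.) For $S\subsetneq [n]$, let $\Xi_S$ be the countable family of
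random variables $u_{ij}(y)$, where each coordinate $y_l$ is one of
$z^1_l,z^2_l,\ldots$ or, if $l\in S$, is $x_l$. Let $K_S\su K$ be the random
field generated by their values. For $S\ne \emp$, let $K_{<S}$ be generated by
the fields $K_T$ with $T\subsetneq S$, and let $K^S$ be generated by those with
$T\not\supset S$.

\step{Step 1. Almost surely, $K_S$ and $K^S$ are linearly disjoint over
$K_{<S}$.}
Consider the event that $\sum a_ib_i=0$ and $b_1\ne 0$. Here the $a_i$ are given
integer polynomials in members of $\Xi_S$, and the $b_i$ are given integer
polynomials in members of the families $\Xi_T$, $T\not\supset S$. Suppose that
only $z^1\stb z^t$ occur in them. For $s>t$, form a new event by replacing $x_l$
with $z_l^s$ for every $l\notin S$. By symmetry, the probability that the
original event occurs and none of $N$ such new events occurs is at most
$1/(N+1)$. So, almost surely, if the original event occurs then one of the new
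events occurs. The replacement does not change the $a_i$, and it moves the $b_i$
into $K_{<S}$. As there are only countably many events of this form, the claim
follows.

\step{Step 2. Passing to finitely generated fields.}
We choose finite families $\Xi'_S\su \Xi_S$ by downward induction on $|S|$,
starting with $\Xi'_{\hat\jmath}=\{ u_{ij}(x)\colon i\le k\}$. Let $K'_S$ be
generated by the values of $\bigcup_{T\su S}\Xi'_T$, and define $K'_{<S}$
accordingly. Suppose that $\Xi'_S$ has been chosen, where $S\ne \emp$. The ideal
of algebraic relations of $\Xi'_S$ over $K_{<S}$ is finitely generated. Hence,
by enlarging the families $\Xi'_T$ $(T\subsetneq S)$, we can ensure that with
probability as close to $1$ as we wish it is generated by polynomials over
$K'_{<S}$. This event depends only on $x_S$ and on the points $z^s$; if it
occurs, we call $x_S$ {\it good}. In this case $K'_S$ and $K_{<S}$ are linearly
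disjoint over $K'_{<S}$.

By Fubini's theorem we can fix the points $z^s$ such that Step 1 holds for
almost every $x$, and all the $x_S$ are good outside a set of measure less than
$\ep /3$. Colour $x_{\hat\jmath}$ by the ideal of integer polynomial relations
between the values of $\bigcup_{T\su \hat\jmath}\Xi'_T$. There are countably
many colours, and the colour classes are measurable. So we can cover all but
measure $2\ep /3$ of $\prod_{i\ne j}V_i$ by finitely many disjoint monochromatic
internal sets, on which all the $x_S$ $(\emp \ne S\su \hat\jmath )$ are good. A
{\it cell} is a set $\{ x\colon x_{\hat\jmath}\in C_j\ (j=1\stb n)\}$, where
each $C_j$ is one of these internal sets.

\step{Step 3. $F$ vanishes identically on each cell of positive measure.}
Such a cell contains a point $x$ at which Step 1 holds and $F(x)=0$. Let $x'$ be
any point of the cell. Since the colours agree, there are compatible
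isomorphisms $\psi_S\colon K'_S(x)\to K'_S(x')$ which match the generators. We
show that they have a common extension to the ring generated by the fields
$K'_S(x)$.

List the sets $S$ in order of increasing size, and start with $\psi_\emp$.
Suppose that the extension is defined on the ring $R$ generated by the fields
preceding $K'_S$. On the ring generated by the $K'_T$ $(T\subsetneq S)$ it
agrees with $\psi_S$, and thus it is injective there. Therefore it extends to
$R[K'_{<S}]$. This ring is contained in $K^S$. By Steps 1 and 2, $K^S$ and
$K'_S$ are linearly disjoint over $K'_{<S}$, and so
$$R[K'_S]=R[K'_{<S}]\otimes_{K'_{<S}}K'_S.$$
This gives the next extension. The final homomorphism maps $F(x)$ to $F(x')$,
and hence $F(x')=0$.

\medskip
There remain finitely many cells of measure zero. By the case $k=1$ of the
theorem, each of them becomes empty after removing internal sets of arbitrarily
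small measure from the sets $C_j$. Let $Z_j$ consist of the removed points and
of the points that were not covered in Step 2. \hfill $\square$

\section{Lemmas on fields of solutions}
For an Abelian group $H$ and a field $K$, let $\DD_{n,k}(H,K)$ be the set of
functions $f\colon H\to K$ such that $f(x_1+\ldots +x_n)$ is weakly decomposable
of order $k$. These classes increase with $n$ and $k$. They are preserved by
affine substitutions, by field embeddings and by ultraproducts. Orders add under
addition and multiply under multiplication.

\begin{lemma}\label{lid}
For every $D,n,k$ there is a finite set $W\su \zz^D$ such that, over any field
$K$, a function $f\in \DD_{n,k}(\zz^D,K)$ vanishing on $W$ is identically zero.
\end{lemma}

\begin{proof}
Let $N$ be large, and let $W$ be the Euclidean ball of radius $Dn^2N^2$ about
the origin. Suppose that $f\ne 0$ vanishes on $W$, and let $a$ be a point of its
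support nearest to the origin. The function $g(x)=f(a+x)f(a-x)$ belongs to
$\DD_{n,k^2}$, and $g(0)\ne 0$. If $g(x)\ne 0$, then $|a\pm x|\ge |a|$, and thus
$2|a\cdot x|\le |x|^2$. Hence the support of $g$ meets $[-nN,nN]^D$ inside a
slab of width $1$.

Let $V=[-N,N]^D\cap \zz^D$. The support of $g(x_1+\ldots +x_n)$ in $V^n$ has
density $O_D(1/N)$. It contains at least $c|V|^{n-1}$ solutions of
$x_1+\ldots +x_n=0$, where $c>0$ depends only on $n$ and $D$. Each solution is
determined by any $n-1$ of its coordinates. For large $N$ this contradicts
Theorem \ref{t4} with $\ep =c/n$.
\end{proof}

Let $\DD (G)$ be the algebra of continuous functions that belong to some
$\DD_{n,k}(G,\cc )$. We fix a finitely generated dense subgroup $H$ of $G$. Then
$mH$ is dense in $mG$ for every $m$. When working on $G^r$ we use $H^r$. We
write $T_gf(x)=f(x+g)$ and $\De_g=T_g-1$.

\begin{lemma}\label{ldom}
Let $f_1\stb f_r\in \DD (G)$, and let $R$ be the $\cc$-algebra generated by the
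functions $T_gf_i$ $(g\in H)$. There is an $m$ such that $R|_{mG}$ is an
integral domain whose field of fractions is finitely generated over $\cc$. A
nonzero element of this domain does not vanish identically on any coset of any
$m'G$ contained in $mG$.
\end{lemma}

\begin{proof}
We identify the functions with their restrictions to $H$. Let
$f_i\in \DD_{n,k}$ for every $i$, and let $W\su H$ be given by Lemma \ref{lid}
for the order $2k$. Then, over any field, an element of $\DD_{n,k}$ is
determined by its values on $W$. Let $R_W$ be the algebra generated by the
$T_gf_i$ $(g\in W)$.

For an ultrafilter $\xi$ on $H$, let $I_\xi$ be the prime ideal of those
elements of $R$ that vanish $\xi$-almost everywhere. Then $R/I_\xi$ is a subring
of the algebraically closed field $\cc^H/\xi$. It is generated by the values of
the functions $f_i^\xi (g)=T_gf_i+I_\xi$, which belong to
$\DD_{n,k}(H,\cc^H/\xi )$. An automorphism of $\cc^H/\xi$ that fixes their
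values on $W$ fixes all their values. Hence $R/I_\xi$ and
$R_W/(I_\xi \cap R_W)$ have the same field of fractions. Moreover,
$I_\xi \cap R_W$ determines $I_\xi$. Indeed, if two ultrafilters give the same
ideal of $R_W$, then we can embed the two ultrapowers in a common field over
$\cc$ so that the values on $W$ agree, and then all values agree.

Every minimal prime of $R_W\su \cc^H$ is of the form $I_\xi \cap R_W$. Therefore
the ideals $I_\xi$ for which the transcendence degree of $R/I_\xi$ is maximal
lie over minimal primes of $R_W$, and there are finitely many of them. The
translations permute them, so one such $I_\xi$ is invariant under some $mH$. Let
$a+mH\in \xi$. If $\phi \in I_\xi$ and $W'\su H$ is finite, then $\phi$ vanishes
on $x+mW'$ for $\xi$-almost every $x$. By Lemma \ref{lid}, $\phi$ vanishes on
$a+mH$. Thus $R|_{a+mH}=R/I_\xi$, and translating by $a$ gives the first
statement. If $\phi \in R$ vanishes on a coset of $m'G$ in $mG$, then a finite
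product of its $mH$-translates vanishes on $mG$. This gives the second
statement.
\end{proof}

Two elements of $\DD (G)$ have the same {\it germ} if they agree on some $mG$.
By Lemma \ref{ldom}, the germs form an integral domain. We denote its field of
fractions by $Q(G)$. Surjective linear substitutions $G^r\to G^s$ with integer
coefficients induce embeddings $Q(G^s)\to Q(G^r)$. All subfields considered
below contain $\cc$, and a product of subfields means their compositum.

Every finite subset of $Q(G)$ lies in a finitely generated subfield on which
some $mH$ acts by translations. We call such subfields {\it stable}. The action
is uniquely determined once $m$ is replaced by a suitable multiple. {\it From
now on, a translation of a stable field means $T_g$ with $g\in mH$, where $m$ is
sufficiently divisible. We may replace $m$ by a multiple finitely many times
during a proof.}

\begin{lemma}\label{lsp}
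There is an ultrafilter $\UU$ on $H$, containing every $mH$, with the following
property. If $r\ge 0$ and $\Psi \in \DD (G\times G^r)$ has nonzero germ, then
$\Psi (g,\cdot )$ has nonzero germ for $\UU$-almost every $g$.
\end{lemma}

\begin{proof}
Let $A_\Psi$ be the set of these $g$. Suppose that $A_\Psi \cap mH=\emp$. The
functions $\Psi (\cdot ,y)$ belong to a fixed class $\DD_{n,k}$; let $W$ be
given by Lemma \ref{lid}. For some $m'$ we have $\Psi =0$ on $mW\times m'G^r$,
and hence on $mH\times m'G^r$, a contradiction. Furthermore,
$A_\Psi \cap A_{\Psi'}$ contains the set belonging to $\Psi (g,y)\Psi'(g,y')$.
So the sets $A_\Psi$ and $mH$ have the finite intersection property.
\end{proof}

Thus any finite system of equations and inequations in $Q(G^r)$ remains valid if
we replace one variable by $\UU$-almost any $g\in H$. We call this operation
{\it specialization}. An element $a/b$ that is invariant under the translations
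of one variable is equal to its specializations in that variable, as
$a(x+g,y)b(x,y)=a(x,y)b(x+g,y)$. In particular, an element invariant under all
translations is constant.

We shall use the following standard fact.

\begin{lemma}\label{lld}
Let a group act on a field $\Lambda$ with fixed field $C$, and let $L$ be an
invariant subfield. Then $L$ and $C$ are linearly disjoint over $L\cap C$.
Consequently:
\begin{enumerate}[{\rm (i)}]
\item If $L\cap C\su C'\su C$ and $\Lambda =LC'$, then $C'=C$.
\item If $\Lambda =LC$ and $M\supset L$ is an invariant subfield, then
$M=L(M\cap C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A shortest $L$-linear relation between given elements of $C$, with one
coefficient equal to $1$, has invariant coefficients. This proves the first
statement. In (i) it follows that $LC'$ and $C$ are linearly disjoint over $C'$.
In (ii) it follows that $M$ and $LC$ are linearly disjoint over $L(M\cap C)$.
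\end{proof}

We denote the variables of $G^{n+1}$ by $x,h_1\stb h_n$. The sets $\om \su [n]$
are regarded as the vertices of a cube, and we put $h_\om =\sum_{j\in \om}h_j$.
For a field $F\su Q(G)$ and for a point $\phi$ of a commutative algebraic group
with coordinates in $Q(G)$, let
$$F_\om =\{ \psi (x+h_\om )\colon \psi \in F\} ,\qquad
\square_n\phi =\sum_{\om \su [n]}(-1)^{|\om |}\phi (x+h_\om ).$$
For the group $\cc^\times$, the operators $\De_g$ and $\square_n$ are understood
multiplicatively. Each symmetry of the cube is induced by a linear change of
variables.

Let $Q_n(G)$ be the field of those $\phi \in Q(G)$ for which $\phi (x+h_{[n]})$
is a rational function of elements of $Q(G^{n+1})$, each omitting some $h_j$.
Then $Q_1(G)=\cc$, and every element of $Q_n(G)$ lies in a stable subfield of
$Q_n(G)$. The next lemma eliminates the arbitrary factors from our equation.

\begin{lemma}\label{ldes}
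Let $F$ be stable, and let $\phi \in F$.
\begin{enumerate}[{\rm (i)}]
\item If $\phi \in Q_n(G)$, then $\phi (x)\in \prod_{\om \ne \emp}F_\om$.
\item If $\phi$ is the germ of a continuous element of $\DD_{n,k}(G,\cc )$, then
$\phi (x)$ belongs to the ring generated by the $n$ fields
$\prod_{\om \ni j}F_\om$. In particular, $\phi \in Q_n(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove the corresponding statements at the opposite vertex $[n]$. Introduce
new variables $z_j^s$, and order all variables as
$$x,\ z_1^1,z_1^2\stb h_1,\ z_2^1,z_2^2\stb h_2,\ \ldots ,\
z_n^1,z_n^2\stb h_n.$$
Consider all complex functions of finitely many of these variables, each ranging
over $H$. Identify two functions if they agree for $\UU$-almost every value of
the first variable, for $\UU$-almost every value of the second, and so on. We
obtain a field. By Lemma \ref{lsp}, it contains $Q(G^r)$ for every choice of $r$
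variables.

For $S\su [n]$, let $K_S$ be the subfield of functions not involving the $h_j$
$(j\notin S)$. Let $M_S\su K_S$ be generated by the elements
$\psi (x+y_1+\ldots +y_n)$, where $\psi \in F$, and $y_j$ is some $z_j^s$ or, if
$j\in S$, is $h_j$. List the proper subsets $S_1\stb S_r$ of $[n]$ in order of
increasing size. For $0\le t\le r$ put
$$N_t=M_{[n]}\prod_{s\le t}K_{S_s},\qquad
L_{t,j}=M_{\hat\jmath}\prod_{s\le t,\ j\notin S_s}K_{S_s},$$
and let $R_t$ be the ring generated by $L_{t,1}\stb L_{t,n}$. The element
$\xi =\phi (x+h_{[n]})$ lies in $N_0$. It lies in ${\rm Frac}\,R_r$ in case (i),
and in $R_r$ in case (ii). We show that the index can be lowered from $t$ to
$t-1$.

Let $S=S_t$ and $J=M_S\prod_{T\subsetneq S}K_T$. The fields $K_S$ and $N_{t-1}$
are linearly disjoint over $J$. Indeed, in a linear relation between elements of
$K_S$ with coefficients in $N_{t-1}$, replace $h_j$ by $z_j^s$ for all
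$j\notin S$, with $s$ large. This preserves the order of the variables, and
hence all equations and inequations, and it moves the coefficients into $J$.
Since $J\su R_{t-1}$, we get
$N_{t-1}\cap {\rm Frac}\,R_t={\rm Frac}\,R_{t-1}$.

If $\xi \in R_t$, then $b\xi \in R_{t-1}\otimes_JK_S$, where $b$ is a product of
nonzero elements of the domains $L_{t-1,j}\otimes_JK_S$ $(j\notin S)$. The
module $(N_{t-1}/R_{t-1})\otimes_JK_S$ is free over each of these domains,
because $N_{t-1}/R_{t-1}$ is a vector space over $L_{t-1,j}$. So multiplication
by $b$ is injective on it, and $\xi \in R_{t-1}$.

We conclude that $\xi \in {\rm Frac}\,R_0$ or $\xi \in R_0$, respectively.
Specializing the variables $z_j^s$ completes the proof.
\end{proof}

The following lemma is an algebraic counterpart of the description of the
Host--Kra factors as Abelian group extensions \cite{HK}; see also \cite{CS}.
The commutator argument in Step 3 comes from that theory. Step 2 follows the
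Galois theory of strongly normal extensions, as in \cite{BB}. We use the
theorems of Weil \cite{W}: a variety with a generically associative and
generically invertible rational law of composition is birational to an algebraic
group, and a rational action of this group becomes regular on a suitable
birational model.

\begin{lemma}\label{lgr}
Let $n\ge 2$, and let $E\subsetneq F\su Q_n(G)$ be stable fields with
$F\cap Q_{n-1}(G)\su E$. Then there are a group $A$, which is $\cc$,
$\cc^\times$ or an Abelian variety, and a point $\phi \in A(F)\se A(E)$ such
that $\De_g\phi \in A(E)$ for every translation $T_g$, and
$\square_n\phi \in A(\prod_\om E_\om )$.
\end{lemma}

\begin{proof}
If the algebraic closure of $E$ in $F$ is larger than $E$, we replace $F$ by it.
So we may assume that $F/E$ is finite or regular. Put $L=\prod F_\om$ and
$L_E=\prod E_\om$. For an edge $e=\{ \om ,\om'\}$ of the cube let
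$N_e=L_E\prod_{\eta \notin e}F_\eta$. By symmetry, statements about edges need
only be checked for $e=\{ \emp ,\{ 1\} \}$. We denote these two vertices by $0$
and $1$, and write $N=N_e$ and $N^*=\prod_{\eta \notin e}F_\eta$.

\step{Step 1. If $\om \in e$, then $L=N_eF_\om$, and $N_e$ and $F_\om$ are
linearly disjoint over $E_\om$.}
By Lemma \ref{ldes}, $L=N^*F_0$ and $N=N^*E_0$. The fixed field in $L$ of the
translations of $h_1\stb h_n$ is $F_0$, by specialization. So $N^*$ and $F_0$
are linearly disjoint over their intersection. If $\psi \in F$ and
$\psi (x)\in N^*$, then specializing $h_1$ shows that $\psi (x)$ lies in the
product of the fields $F_\eta$ with $\emp \ne \eta \su \{ 2\stb n\}$. Thus
$\psi \in Q_{n-1}(G)$, and $\psi \in E$. Hence $N^*\cap F_0\su E_0$, and the
claim follows.

\step{Step 2. The Galois group.}
Let $M=FF'$ be the residue field of a minimal prime of $F\otimes_EF$, where the
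prime sign refers to the second factor. There are finitely many minimal primes,
so the translations act diagonally on $M$. Let $C$ be the fixed field. We claim
that
\begin{equation}\label{e3}
M=FC.
\end{equation}
By Step 1, there is a minimal prime of $L\otimes_NL$ whose residue field
$\Lambda$ contains $M$ as the subfield $F_1F_1'$. Also, $\Lambda =LF_0'$. The
translations of $h_2\stb h_n$ have fixed field $F_0F_1$ in $L$. By Lemma
\ref{lld}(i), their fixed field in $\Lambda$ is $F_0F_1F_0'$. Therefore
$$F_1\su F_1F_1'\su F_1\cdot F_0F_0'.$$
The translations of $h_1$ fix $F_0F_0'$ pointwise and act diagonally on
$F_1F_1'$. So \eqref{e3} follows from Lemma \ref{lld}(ii).

The fields $F$ and $C$ are linearly disjoint over $\cc$. If $F/E$ is finite,
this gives $C=\cc$ and $M=F$ for every choice of $M$. Thus $F/E$ is a Galois
extension. Its group $\GG$ is finite and is normalized by the translations, so
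we may assume that it commutes with them.

Let $F/E$ be regular, and let $Y$ be a variety over $E$ with function field $F$.
Then $M$ is the function field of $Y\times Y$. The inclusion $C\su M$ defines a
rational map $\delta$ from $Y\times Y$ to a complex variety $\GG$ with function
field $C$. We have $M=FC=F'C$ and $\dim \GG =\dim Y$. Let $y_1,y_2,y_3$ be
independent generic points of $Y$, and put $\delta_{ij}=\delta (y_i,y_j)$. Any
two of $\delta_{12},\delta_{23},\delta_{13}$ generate $E(y_1,y_2,y_3)$ over
$E(y_1)$. Hence they are independent, and by Lemma \ref{lld}(i) they generate
the field of invariants. So $\delta_{13}=\delta_{12}*\delta_{23}$ defines a
generically invertible rational law of composition on $\GG$. Using four points
we see that it is associative.

By Weil's theorems we may take $\GG$ to be a connected algebraic group, and the
formula $y_1\delta_{12}=y_2$ defines an action of $\GG$ on $F$. Since
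$\delta (y,ya)=a$ for generic $a$, the action is faithful. It commutes with the
translations, because $\delta$ is invariant. Its fixed field is $E$, because it
is generically transitive on $Y$.

In both cases we have a nontrivial group $\GG$ of automorphisms of $F$,
commuting with the translations, whose fixed field is $E$.

\step{Step 3. Automorphisms along edges.}
Let $a\in \GG$. By Step 1, there is an automorphism $a_e$ of $L$ that fixes $N$
pointwise and acts as $a$ on $F_0$. We show that it acts as $a$ on $F_1$ as
well. For $\psi \in F$ there are $\alpha_i,\beta_i\in F$ and $\nu_i\in N^*$ with
$\sum \beta_i(x)\nu_i\ne 0$ and
\begin{equation}\label{e4}
\sum_i\bigl( \psi (x+h_1)\beta_i(x)-\alpha_i(x)\bigr) \nu_i=0.
\end{equation}
Specialize $h_1=g$. The $\nu_i$ remain in $N^*$, and the brackets are now in
$F_0$. Apply $a_e$, and use $aT_g=T_ga$. We see that \eqref{e4}, with
$a\psi ,a\alpha_i,a\beta_i$ in place of $\psi ,\alpha_i,\beta_i$, holds after
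almost every specialization. Therefore it holds in $L$. Comparing this with the
image of \eqref{e4} under $a_e$, we get $a_e(\psi (x+h_1))=(a\psi )(x+h_1)$.

Since $n\ge 2$, there are two edges $e,e'$ at the vertex $0$. The commutator of
$a_e$ and $b_{e'}$ acts as the commutator of $a$ and $b$ on $F_0$, and trivially
on every other $F_\om$. By Lemma \ref{ldes}(i), it is trivial on $F_0$. Thus
$\GG$ is commutative.

By Lemma \ref{lld}(i), the fixed field of $\{ a_e\colon a\in \GG \}$ is $N_e$.
We claim that $\bigcap_eN_e=L_E$. For a set $I$ of vertices put
$L(I)=L_E\prod_{\om \in I}F_\om$. If $I$ is nonempty and proper, then there is
an edge $e=\{ \om ,\om'\}$ with $\om \in I$ and $\om'\notin I$, and Step 1 gives
$L(I)\cap N_e=L(I\se \{ \om \} )$. Starting from any $N_e$ and removing the
vertices one by one, we obtain the claim.

\step{Step 4. Construction of $\phi$.}
It suffices to find $A$, a point $\phi \in A(F)$ and a nontrivial homomorphism
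$\chi \colon \GG \to A(\cc )$ with $a\phi =\phi +\chi (a)$. Indeed, then
$\phi \notin A(E)$, while $\De_g\phi$ is fixed by $\GG$, and $\square_n\phi$ is
fixed by every $a_e$.

In the finite case we take $A=\cc^\times$ and an eigenvector of $\GG$ in $F$
belonging to a nontrivial character. In the regular case let $y_1\stb y_s$ be
the conjugates over $E$ of a sufficiently general algebraic point of $Y$. Then
$\phi_0(y)=\sum_i\delta (y_i,y)$ is a point of $\GG (F)$, and
$a\phi_0=\phi_0+sa$. By the structure theory of connected commutative algebraic
groups, $\GG$ has a nontrivial quotient $A$ of one of the three kinds. Let
$\phi$ be the image of $\phi_0$.
\end{proof}

\section{Lemmas on theta functions}
We recall some classical facts \cite[\S\S 2, 3]{M}. Every divisor on an Abelian
variety $B=V/\Ga$ is the divisor of a theta function, which is unique up to a
factor $e^{q}$ with $\deg q\le 2$. With a suitable factor the theta function
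becomes {\it normalized}; that is, its multipliers are
\begin{equation}\label{e5}
\chi (\ga )\exp \bigl( \pi \lan z,\ga \ran +\tfrac{\pi}{2}\lan \ga ,\ga \ran
\bigr) .
\end{equation}
Here $\lan \cdot ,\cdot \ran$ is a Hermitian form whose imaginary part is
integral on $\Ga$, and $\chi (\ga )=\pm e^{i\lambda (\ga )}$, where
$\lambda \colon V\to \rr$ is real linear and the sign is periodic in $\ga$. The
form is zero if the divisor is principal. Suppose that there is a nonzero entire
function with the multipliers \eqref{e5}. Then the form is positive
semidefinite, its kernel $V_0$ covers an Abelian subvariety $B_0$, and all such
entire functions are theta functions of $B/B_0$.

A {\it generalized theta function} is a product $w=\vt \cdot s$, where $\vt$ is
a theta function, and $s$ is a meromorphic function annihilated by all
sufficiently long products of differences along $\Ga$. We refer to the
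multipliers of $\vt$ as those of $w$. Then
\begin{equation}\label{e6}
w(z+\ga )=e^{\ell_\ga (z)}\sum_i p_i(\ga )w_i(z),
\end{equation}
where the $p_i$ are polynomials on $\Ga$, and the $w_i$ are generalized theta
functions with the same multipliers. By \eqref{e5}, we may take $\ell_\ga (z)$
to be polynomial in $(\ga ,z)$. The derivatives of theta functions are
generalized theta functions.

Choose a normalized entire theta function $\vt_0$ with positive definite form,
and put $\zeta_i=\partial_i\log \vt_0$ $(i=1\stb \dim V)$. The periods
$\zeta_i(z+\ga )-\zeta_i(z)$ form a basis of the antilinear functions of $\ga$.

\begin{lemma}\label{lgen}
\begin{enumerate}[{\rm (i)}]
\item The generalized theta functions with the multipliers of $\vt$ are the
elements of $\vt \cdot \cc (B)[z,\zeta ]$.
\item Every entire generalized theta function is a finite sum of polynomials
times derivatives of entire theta functions with the same multipliers.
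\end{enumerate}
\end{lemma}

\begin{proof}
(i) The periods of the $z_i$ and $\zeta_i$ form a basis of
${\rm Hom}(\Ga ,\cc )$. The highest nonzero difference
$\De_{\ga_1}\cdots \De_{\ga_k}s$ is a symmetric multiadditive function of
$\ga_1\stb \ga_k$ with values in $\cc (B)$. So it equals the $k$-th difference
of a polynomial of degree $k$ in $z,\zeta$ over $\cc (B)$. Subtract this
polynomial, and use induction on $k$.

(ii) We may assume that the multipliers of $w\ne 0$ are \eqref{e5}. Put
$D_\ga w=e^{-\ell_\ga}T_\ga w-w$, and let
$\sigma (\ga_1\stb \ga_k)=D_{\ga_1}\cdots D_{\ga_k}w$ be the highest nonzero
expression of this form. It is symmetric and multiadditive, and its values are
entire functions with the multipliers \eqref{e5}. If $k=0$, we are done.

Let $k>0$ and $w_1=D_{\ga_2}\cdots D_{\ga_k}w$. For $\ga \in \Ga \cap V_0$, the
function $T_\ga w_1-w_1=\sigma (\ga ,\ga_2\stb \ga_k)$ is constant along $V_0$.
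So the derivatives of $w_1$ along $V_0$ are periodic on the cosets of $V_0$, and
$w_1$ is affine on these cosets. Thus the real multilinear extension of $\sigma$
is complex linear on $V_0$ in each variable. The real linear forms with this
property are spanned by the coordinates $\ga_{(i)}$ of $\ga$ and by the forms
$\lan e_i,\ga \ran$, where $(e_i)$ is the basis of $V$. On the other hand, if
$\vt$ has the multipliers \eqref{e5}, then
$e^{-\ell_\ga}T_\ga (z^\beta \partial^\alpha \vt )$ is a polynomial in $\ga$
with leading term
$$\prod_i\ga_{(i)}^{\beta_i}\cdot \prod_i(\pi \lan e_i,\ga \ran )^{\alpha_i}
\cdot \vt .$$
Hence we can lower $k$ by subtracting a sum of functions
$z^\beta \partial^\alpha \vt$ with $\vt$ entire.
\end{proof}

A continuous map from $mG$ to $\cc$, $\cc^\times$ or an Abelian variety is
{\it polynomial of degree at most $k$} if all its differences of order $k+1$
vanish. Such a map lifts to a polynomial of degree at most $k$ with values in
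the universal covering space. (Lift the $k$-th difference, which is
multiadditive, and use induction.)

An action on an irreducible variety is {\it minimal} if there is no nonempty
proper invariant Zariski closed subset. Minimality passes to subgroups of finite
index, and a minimal action has no nonzero invariant divisor. A {\it base}
consists of an Abelian variety $B=V/\Ga$, a polynomial $P\colon G\to V$ with
$P(0)=0$, and a minimal action of some $mH$ on $B$ by affine maps with unipotent
linear parts, such that $P(x+g)=g\cdot P(x)$ in $B$ for $x\in mG$ and $g\in mH$.

\begin{lemma}\label{lbase}
Let $V'/\Ga'$ be an Abelian variety, and let $P'\colon G\to V'$ be a polynomial.
There are a base $(B,P)$ and an affine map $\alpha \colon V\to V'$, inducing a
map $B\to V'/\Ga'$, such that $P'-\alpha \circ P$ takes values in $\Ga'$ on some
$mG$.
\end{lemma}

\begin{proof}
Let $B_1$ be the space of polynomial maps $H\to V'$ of degree at most $\deg P'$,
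modulo those with values in $\Ga'$. It is a power of $V'/\Ga'$, and $H$ acts on
it by unipotent automorphisms. By Weyl's equidistribution theorem, for each
point there is an $m$ such that the closure of its $mH$-orbit is a coset of a
connected real torus. The Zariski closure is then a coset of an Abelian
subvariety. For the point $P'|_H$ let this coset be $P'+B$. We transfer the
action to $B$, let $P$ be a lift of $x\mapsto T_xP'-P'$, and put
$\alpha (z)=(P'+z)(0)$.

Suppose that the action is not minimal. After increasing $m$, there is an
invariant coset of a proper Abelian subvariety $B_2$. Then the action on $B/B_2$
has a fixed point. Being unipotent, it is trivial on a nonzero quotient of
$B/B_2$. This is impossible, since the orbit of $0$ is Zariski dense.
\end{proof}

By Theorem \ref{t2}, the theta polynomials belong to $\DD (G)$. Let
$\Theta =\Theta (G)\su Q(G)$ be the field generated by their germs. If $(B,P)$
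is a base and $\vt$ is an entire theta function, then $\vt \circ P$ has nonzero
germ, by minimality. So, by Lemma \ref{lgen}, $w\circ P$ is a well-defined
element of $\Theta$ for every generalized theta function $w$. In this way we
regard $\cc (B)$ as a subfield of $\Theta$, and the $\zeta_i$ as elements of
$\Theta$. Let $t_1\stb t_d$ be the coordinate functions on $G$. Let $U_B$ be the
group of elements $e^q\cdot \vt \circ P$, where $q$ is a polynomial and $\vt$ is
a theta function. We put
$$\Theta_0=\bigcup \cc (B),\qquad \Sc =\bigcup \cc (B)[t,\zeta ],\qquad
U=\bigcup U_B,$$
the unions being taken over all bases.

By Lemma \ref{lbase} and \eqref{e6}, any finite number of functions \eqref{e2}
can be expressed by means of a single base. In particular, the three unions are
directed. By Lemma \ref{lgen}(i), the germ of every theta polynomial belongs to
the ring $\RR =\sum_{u\in U}\Sc u$. Also, $\Theta_0$ consists of $0$ and of the
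quotients $(\vt_1\circ P')/(\vt_2\circ P')$, where $P'$ is any polynomial,
$\vt_1,\vt_2$ are entire with the same multipliers, and the denominator has
nonzero germ. It follows that $\Theta_0$, like $\Theta$, is preserved by
specialization. All these objects are preserved by surjective linear
substitutions.

\begin{lemma}\label{lU}
Let $u=e^q\cdot \vt \circ P\in U_B$.
\begin{enumerate}[{\rm (i)}]
\item All multiplicative differences of $u$ of sufficiently high order lie in
$\cc (B)^\times$.
\item The divisor of $\vt$ on $B$ depends only on $u$. We denote it by $\dv u$.
If $\dv u=0$, then $u$ is the exponential of a polynomial.
\item The group $U/\Theta_0^\times$ is torsion free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha_g$ be a lift to $V$ of the action of $g$. By \eqref{e6},
$T_gu=e^{q'}\cdot (\vt \circ \alpha_g)\circ P$. The translations act unipotently
on the N\'eron--Severi group and on ${\rm Pic}^0B$, and hence on ${\rm Pic}\,B$.
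So a long product of differences, with steps in a finite generating set,
transforms $u$ into $e^{q''}r$ with $r\in \cc (B)^\times$. Further differences
remove the exponential factor. This proves (i). The divisor of the resulting $r$
is the corresponding difference of the divisor $D$ of $\vt$. If $u=1$, then
$r=1$, and all high differences of $D$ vanish. As there is no nonzero invariant
divisor, $D=0$. This proves (ii).

If $u^k=r\in \cc (B)$, then $\dv r=k\,\dv u$. So $r$ has a meromorphic $k$-th
root on $V$, and this root is $k\Ga$-periodic. It defines an element $r_1$ of
$\Theta_0$. Since $(u/r_1)^k=1$, the quotient $u/r_1$ is constant, which proves
(iii).
\end{proof}

Given a base and $u_1\stb u_r\in U_B$, we define a smooth variety $X$ over $B$
as follows, treating $t_i,\zeta_i,u_i$ for the moment as indeterminates. Over a
small affine open set $O\su B$, the coordinate ring of $X$ is
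\begin{equation}\label{e7}
\cc [O]\bigl[ t_i,\ \zeta_i-a_i,\ (u_i/b_i)^{\pm 1}\bigr] .
\end{equation}
Here $a_i,b_i\in \cc (B)$ are such that $\zeta_i-a_i$ is holomorphic over $O$,
and $\dv b_i=\dv u_i$ on $O$. The generic fibre of $X$ has coordinate ring
$R_X=\cc (B)[t,\zeta ,u^{\pm 1}]$.

The periods of the $\zeta_i$ give a basis of $H^1(B,\OO )$. So for $r=0$ we have
$X=\aff^d\times B^\natural$, where $B^\natural$ is the universal vector
extension of $B$. By a theorem of Coleman \cite[Corollary 2.7]{C} and Laumon
\cite[Th\'eor\`eme 2.4.1]{La}, $H^0(B^\natural ,\OO )=\cc$ and
$H^1(B^\natural ,\OO )=0$. Hence
\begin{equation}\label{e8}
H^0(\aff^d\times B^\natural ,\OO )=\cc [t],\qquad
H^1(\aff^d\times B^\natural ,\OO )=0.
\end{equation}

\begin{lemma}\label{lmod}
Let finitely many elements of $\Sc$ and of $U$ be given. There are a base and
elements $u_1\stb u_r\in U_B$, multiplicatively independent modulo
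$\Theta_0^\times$, such that
\begin{enumerate}[{\rm (i)}]
\item the given elements lie in $\cc (B)[t,\zeta ]$ and in
$\cc (B)^\times u_1^\zz \cdots u_r^\zz$, respectively;
\item the $t_i,\zeta_i,u_i$ are algebraically independent over $\cc (B)$;
\item the translations of $\cc (X)\su \Theta$ are automorphisms of $X$, and
their action is minimal.
\end{enumerate}
If no elements of $U$ are given, we can take $r=0$.
\end{lemma}

\begin{proof}
Start with a base that carries the given elements. By Lemma \ref{lU}(i), the
translates of the given elements of $U$ generate a finitely generated group
modulo $\cc (B)^\times$, on which the action is unipotent. Enlarge the base so
that the elements of this group lying in $\Theta_0$ lie in $\cc (B)$. Then the
group is free, by Lemma \ref{lU}(iii). Choose a basis $u_1\stb u_r$ in which the
action is triangular, and choose coordinates on $V$ such that the action on the
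periods of the $\zeta_i$ is triangular. Then
$$T_gu_i\in \cc (B)^\times u_1^\zz \cdots u_{i-1}^\zz \,u_i,\qquad
T_g\zeta_i\in \zeta_i+\sum_{j<i}\cc \,\zeta_j+\cc (B)+\cc [t].$$
These formulas respect the rings \eqref{e7}. For the $u_i$ this holds because
$\dv$ commutes with translations. For the $\zeta_i$ it holds because the
formula, apart from its polynomial term, is an identity between meromorphic
functions on $V$.

We adjoin the coordinates $t_i,\zeta_i,u_i$ to $B$ one at a time, in this order,
and prove (ii) and (iii) by induction. Let $X'$ be the variety already
constructed, and let $X''\to X'$ be the next one, with the new indeterminate
$y$. The formulas above define an action on $X''$. Suppose that $X''$ has a
nonempty proper closed invariant subset. By the minimality of $X'$, its generic
fibre is nonempty and finite. Let it be the zero set of the squarefree
polynomial $y^s+c_{s-1}y^{s-1}+\ldots +c_0$ over $\cc (X')$.

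If $y$ is one of the $t_i,\zeta_i$, then $y+c_{s-1}/s$ is invariant. Its polar
divisor comes from $X'$, and so it is zero. By \eqref{e8}, this function is an
invariant element of $\cc [t]$, that is, a constant, which is absurd. If
$y=u_i$, then $y^s/c_0$ is invariant, and its divisor is zero for the same
reason. Thus $c_0\in \cc (B)^\times u_1^\zz \cdots u_{i-1}^\zz$. The element
$u_i^s/c_0$ of $Q(G)$ is invariant, and hence constant. This contradicts the
independence of the $u_j$.

So $X''$ is minimal. The kernel of $\cc (X')[y]\to Q(G)$ defines a nonempty
closed invariant subset of $X''$, and therefore the kernel is zero.
\end{proof}

We call such an $X$ a {\it model}. Every finite subset of $\Theta$ lies in the
function field of a model. Lemma \ref{lmod} also shows that
$$\RR =\bigoplus_{u\in U/\Theta_0^\times}\Sc u.$$
We call the classes $u$ occurring in the decomposition of an element its
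{\it weights}.

\begin{lemma}\label{lval}
Let $X$ be a model for $G$, and let $Y$ be a model for $G^{n+1}$ whose function
field contains every $\cc (X)_\om$. Then the inclusion of $\cc (X)_\emp$ defines
a smooth surjective morphism $Y\to X$. If a prime divisor $\tilde v$ of $Y$ lies
over a prime divisor $v$ of $X$, then the valuation $\tilde v$ extends $v$, and
it is trivial on each field $\prod_{\om \ni j}\cc (X)_\om$.
\end{lemma}

\begin{proof}
The set where the rational map is defined and smooth is open, nonempty and
invariant, and so is its image. Minimality gives the first statement, and
smoothness implies that $\tilde v$ extends $v$. A nonzero element of
$\prod_{\om \ni j}\cc (X)_\om$ is fixed by the translations
$(x,h_j)\mapsto (x+g,h_j-g)$. So the set of those $v$ over which it has a zero
or a pole is finite and invariant, and hence empty.
\end{proof}

In the next two lemmas $A$ is $\cc$, $\cc^\times$ or an Abelian variety, $F$ is
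a stable field, and $\phi \in A(F)$.

\begin{lemma}\label{luni}
If, for every translation $T_g$, all sufficiently high differences of
$\De_g\phi$ vanish, then $\phi \in A(\Theta )$.
\end{lemma}

\begin{proof}
Using finitely many generators $g$, we see that all differences of $\phi$ of
some order $k$ along some $mH$ vanish. Regard the elements of $F$ as fractions
of a domain of continuous functions on $mG$, as in Lemma \ref{ldom}. Say that
$\phi$ is defined at $x$ if, in some affine chart, its coordinates have
denominators not vanishing at $x$. The set of these $x$ is open and nonempty,
and $\phi$ is continuous on it. By induction on $k$, each $\De_g\phi$ is defined
everywhere. So this set is $mH$-invariant, and equals $mG$. Thus $\phi$ is a
continuous polynomial map. It lifts to a polynomial, and so its coordinates
belong to $\Theta$.
\end{proof}

\begin{lemma}\label{lcoc}
If $\De_g\phi \in A(\Theta (G))$ for every translation $T_g$, and
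$\square_n\phi \in A(\Theta (G^{n+1}))$, then $\phi \in A(\Theta (G))$.
\end{lemma}

\begin{proof}
Put $\rho_g=\De_g\phi$ and $\kappa =\square_n\phi$. The hypotheses are preserved
if we change $\phi$ by a point of $A(\Theta )$. The field $F\cap \Theta$ is
finitely generated, so it lies in the function field of a model $X$. Choose $Y$
as in Lemma \ref{lval} with $\kappa \in A(\cc (Y))$. If $T$ is the translation
by $(g,g_1\stb g_n)$, then
\begin{equation}\label{e9}
T\kappa -\kappa =\rho_g(x)+\sum_{\om \ne \emp}(-1)^{|\om |}
\rho_{g+g_\om}(x+h_\om ).
\end{equation}

\step{Case 1: $A$ is an Abelian variety.}
The fibres of $X\to B$ are rational, so $\rho_g$ comes from an affine map
$B\to A$. Its high differences vanish, and Lemma \ref{luni} applies.

\step{Case 2: $A=\cc^\times$.}
Let $D$ be the divisor on $X$ whose coefficient at $v$ is the minimum of
$\tilde v(\kappa )$ over the $\tilde v$ lying over $v$. By \eqref{e9} and Lemma
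\ref{lval}, the divisor of $\rho_g$ is $\De_gD$. The ring $R_X$ has unique
factorization. So, after dividing $\phi$ by an element of $\cc (X)^\times$, we
may assume that $D$ is the inverse image of a divisor $D_0$ on $B$. Then
$\rho_g$ is a unit of $R_X$; thus $\rho_g\in U_B$ and $\dv \rho_g=\De_gD_0$.
Choose $u\in U_B$ with $\dv u=D_0$. By Lemma \ref{lU}(ii), each
$\De_g(\phi /u)$ is the exponential of a polynomial, and Lemma \ref{luni}
applies.

\step{Case 3: $A=\cc$.}
Suppose that $\phi \notin \Theta$. For an open set $O\su X$, let $\MM (O)$
consist of the elements $a+b\phi$, with $a\in \cc (X)$ and $b\in \OO (O)$, such
that $\tilde v(a(x)+b(x)\kappa )\ge 0$ whenever $\tilde v$ lies over a prime
divisor meeting $O$. This is a quasi-coherent sheaf. It is invariant under
translations, by \eqref{e9} and Lemma \ref{lval}. The coefficients $b$ form a
nonzero invariant sheaf of ideals, which is $\OO$ by minimality. So we have an
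exact sequence
\begin{equation}\label{e10}
0\to \OO \to \MM \to \OO \to 0.
\end{equation}
It splits over the inverse image of a nonempty affine open subset of $B$. Let
$a+\phi$ be a section of $\MM$ there. Its differences lie in $R_X$. Replacing
$\phi$ by $a+\phi$, we may assume that $\rho_g\in R_X$ for every $g$.

Enlarge $Y$ so that $R_Y$ contains the image of $R_X$ at each vertex. By
\eqref{e9}, the poles of $\kappa$ on the generic fibre of $Y$ over its base form
an invariant divisor. Hence $\kappa \in R_Y\su \RR (G^{n+1})$. Let $\Pi$ be the
projection of $\RR (G^{n+1})$ onto the sum of the components with weights
$u(x)$, where $u\in U(G)\se \Theta_0$. It commutes with translations. If
$\om \ne \emp$ and $u(x)/u'(x+h_\om )\in \Theta_0$, then $u\in \Theta_0$. (Take
$x+h_\om$ as a new variable, and specialize every variable except $x$.)
Therefore, applying $\Pi$ to \eqref{e9} we obtain
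$$T\Pi \kappa -\Pi \kappa =\rho_g^*(x),$$
where $\rho_g^*$ is the sum of the components of $\rho_g$ of nontrivial weight.
In particular, $\Pi \kappa$ is invariant under the translations of
$h_1\stb h_n$. So $\Pi \kappa =\psi (x)$ with $\psi \in \Theta (G)$, and
$\De_g\psi =\rho_g^*$. Replacing $\phi$ by $\phi -\psi$, we may assume that
$\rho_g\in \cc (B)[t,\zeta ]$.

Now repeat the construction of $\MM$ with a model of the form
$\aff^d\times B^\natural$. By \eqref{e8}, the sequence \eqref{e10} splits
globally, and the differences of a global section $a+\phi$ are polynomials. By
Lemma \ref{luni} we get $\phi \in \Theta$, a contradiction.
\end{proof}

The last lemma provides the bounds on the degrees.

\begin{lemma}\label{ldeg}
Let $n\ge 2$.
\begin{enumerate}[{\rm (i)}]
\item If $u$ is a weight of an element of $\RR \cap Q_n(G)$, then
$\square_nu\in \Theta_0$.
\item Let $(B,P)$ be a base, let $\vt$ be a normalized entire theta function,
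and let $u=e^q\cdot \vt \circ P$. If $\square_nu\in \Theta_0$, then
$e^q\cdot (\partial^\alpha \vt )\circ P\in \TP_n$ for every $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\phi \in \RR \cap Q_n(G)$. Let $\Lambda$ be the group of weights on
$G^{n+1}$ generated by the $u'(x+h_\om )$ with $u'\in U(G)$ and $\om \ne \emp$.
By Lemma \ref{ldes}(i), we have $\phi (x)b=a$, where $b\ne 0$ and all weights of
$a$ and $b$ lie in $\Lambda$. Grading by the cosets of $\Lambda$, we see that
$u(x)\in \Lambda$. After reflecting the cube, this gives
$$u(x+h_{[n]})\in \Theta_0^\times \cdot v_1\cdots v_n,$$
where $v_j$ omits $h_j$. Apply multiplicative differences in $h_1\stb h_n$, with
new variables as steps. This removes the $v_j$. Taking $x+h_{[n]}$ as a new
variable and specializing the $h_j$, we get $\square_nu\in \Theta_0$.

(ii) We regard $\vt$ as a theta function of $\bar B=B/B_0=\bar V/\bar\Ga$, where
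the Hermitian form is positive definite. Let $\bar P\colon G\to \bar V$ be the
image of $P$. Let $k$ be the least degree of the induced maps $mG\to \bar B$.

Suppose that $2k\ge n$. Then $\square_{2k}u\in \Theta_0$. Choose a base $B'$ for
$G^{2k+1}$ whose function field contains this element, and through which all the
maps $P(x+h_\om )$ factor. Its image $B''$ in $\prod_{\om \su [2k]}\bar B$ is an
Abelian subvariety containing the points $(\bar P(x+h_\om ))_\om$ for all
$x,h_j$ in some $mG$. The divisor of $\square_{2k}u$ on $B'$ is principal.
Therefore
\begin{equation}\label{e11}
\sum_\om (-1)^{|\om |}\lan z_\om ,z'_\om \ran =0
\end{equation}
for all tangent vectors $z,z'$ of $B''$.

Let $S\su [2k]$ have $k$ elements. Put $x=0$ and $h_j=0$ for $j\notin S$, and
take the differences of the above points in the remaining variables. We obtain
that $B''$ contains the points $(b\cdot 1_{\om \supset S})_\om$, where $b$ is
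any $k$-th difference of $\bar P$ on $mG$. By the minimality of $k$, these $b$
generate an infinite subgroup of $\bar B$. Let $v\ne 0$ be a tangent vector of
its Zariski closure. Applying \eqref{e11} to $z_\om =v\cdot 1_{\om \supset S}$
and $z'_\om =v\cdot 1_{\om \supset [2k]\se S}$ gives $\lan v,v\ran =0$, which is
impossible. Thus $2k<n$.

We can therefore write $\bar P=P_1+P_2$, where $2\deg P_1<n$ and $P_2$ maps some
$mG$ into $\bar\Ga$. Then $P_2$ depends only on the integer coordinates, and its
coefficients are rational multiples of elements of $\bar\Ga$. So $P_2$ is
periodic modulo $\bar\Ga$. With the notation of \eqref{e5} for $\bar B$, put
$$q_1=q+\pi \lan P_1,P_2\ran +\tfrac{\pi}{2}\lan P_2,P_2\ran +i\lambda (P_2).$$
On a coset where $P_2\equiv c$ modulo $\bar\Ga$, apply \eqref{e5} with
$z=P_1+c$ and $\ga =P_2-c$. Up to a periodic factor, we get
\begin{equation}\label{e12}
e^q\cdot (\partial^\alpha \vt )(\bar P)=e^{q_1-\pi \lan P_1,c\ran}
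\sum_\beta p_\beta \cdot (\partial^\beta \vt )(P_1+c)
\end{equation}
with polynomials $p_\beta$. In particular, $u=e^{q_1}\cdot \vt \circ P_1$ as
germs.

By Theorem \ref{t2} and Lemma \ref{ldes}, $\vt \circ P_1\in Q_n(G)$. So (i)
gives $\square_n(\vt \circ P_1)\in \Theta_0$, and hence
$\square_ne^{q_1}\in \Theta_0$. This element has divisor zero, so it is
constant, and its value at the origin is $1$. Thus $e^{q_1}$ is a polynomial map
of degree less than $n$ on some $mG$. It follows that on $G$ it is the product
of a periodic function and of some $e^{q_2}$ with $\deg q_2<n$. Now \eqref{e12}
proves the statement.
\end{proof}

\section{Proof of Theorem \ref{t3}}
First we prove $Q_n(G)\su \Theta$ by induction on $n$. This is clear for $n=1$.
Let $n\ge 2$, let $F\su Q_n(G)$ be stable, and put $E=F\cap \Theta$. Then $E$ is
stable, and it contains $F\cap Q_{n-1}(G)$ by the induction hypothesis. If
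$E\ne F$, then Lemma \ref{lgr} gives a point $\phi \in A(F)\se A(E)$ that
satisfies the hypotheses of Lemma \ref{lcoc}. So $\phi \in A(\Theta )$, and thus
$\phi \in A(E)$, a contradiction.

Now let $f$ be as in the theorem, and let $F$ be the field generated by the
germs of the functions $T_gf$, for all $g\in H$. It is stable by Lemma
\ref{ldom}, and it lies in $Q_n(G)$ by Lemma \ref{ldes}(ii). Hence
$F\su \cc (X)$ for a model $X$. By Lemmas \ref{ldes}(ii) and \ref{lval}, the
germ of each $T_gf$ has nonnegative valuation along every prime divisor of $X$.
Since $X$ is smooth, these germs are regular functions on $X$.

Fix representations $u_i=e^{q_i}\cdot \vt_i\circ P$ with normalized $\vt_i$. A
regular function on $X$ has the form
$$\phi =\sum_{\beta ,\mu}t^\beta u^\mu s_{\beta \mu}\qquad
(s_{\beta \mu}\in \cc (B)[\zeta ]).$$
By \eqref{e7}, each term is regular. This implies that
$w_{\beta \mu}=\prod_i\vt_i^{\mu_i}\cdot s_{\beta \mu}$ is an entire
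generalized theta function. Define
$$\tilde\phi =\sum_{\beta ,\mu}t^\beta \cdot e^{\sum_i\mu_iq_i}\cdot
w_{\beta \mu}\circ P.$$
By Lemma \ref{lgen}(ii), $\tilde\phi$ is a theta polynomial on $G$. Its germ is
$\phi$, and the map $\phi \mapsto \tilde\phi$ is a ring homomorphism. If
$\phi \in Q_n(G)$, then Lemmas \ref{lgen}(ii) and \ref{ldeg} show that
$\tilde\phi \in \TP_n$.

It remains to pass from germs to functions. Let $\phi_1\stb \phi_s$ be germs of
translates of $f$ that generate $F$. Apply Lemma \ref{ldom} to
$f,\tilde\phi_1\stb \tilde\phi_s$, and let $m$ be the resulting integer. Let
$g\in H$ be arbitrary, and let $\phi$ be the germ of $T_gf$. Then $b\phi =a$ for
some $a,b\in \cc [\phi_1\stb \phi_s]$ with $b\ne 0$. The function
$$\tilde b\cdot (T_gf-\tilde\phi )=\tilde b\cdot T_gf-\tilde a$$
belongs to the algebra of Lemma \ref{ldom} and has zero germ. So it vanishes on
$mG$. For every $y\in mG$, the germ of $T_y\tilde b$ is nonzero, again by Lemma
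\ref{ldom}. Since the germs form an integral domain, the germ of
$T_y(T_gf-\tilde\phi )$ is zero. In particular, $T_gf(y)=\tilde\phi (y)$.

Thus $f$ agrees with an element of $\TP_n$ on each of the finitely many cosets
of $mG$. The indicator functions of these cosets belong to the algebra $\TP_n$,
and therefore $f\in \TP_n$. \hfill $\square$

\begin{thebibliography}{99}

\bibitem{CS} O. Antol\'\i n Camarena and B. Szegedy, Nilspaces, nilmanifolds and
their morphisms, arXiv:1009.3825.

\bibitem{BB} A. Bia\l ynicki-Birula, On Galois theory of fields with operators,
{\it Amer. J. Math.} {\bf 84} (1962), 89--109.

\bibitem{Bo} M. Bonk, The addition formula for theta functions,
{\it Aequationes Math.} {\bf 53} (1997), 54--72.

\bibitem{BK} V. M. Buchstaber and I. M. Krichever, Integrable equations,
addition theorems, and the Riemann--Schottky problem, {\it Russian Math.
Surveys} {\bf 61} (2006), 19--78.

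\bibitem{C} R. F. Coleman, Duality for the de Rham cohomology of an abelian
scheme, {\it Ann. Inst. Fourier} {\bf 48} (1998), 1379--1393.

\bibitem{ES} G. Elek and B. Szegedy, A measure-theoretic approach to the theory
of dense hypergraphs, {\it Adv. Math.} {\bf 231} (2012), 1731--1772.

\bibitem{G} W. T. Gowers, Hypergraph regularity and the multidimensional
Szemer\'edi theorem, {\it Ann. of Math.} {\bf 166} (2007), 897--946.

\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and
nilmanifolds, {\it Ann. of Math.} {\bf 161} (2005), 397--488.

\bibitem{I} A. A. Illarionov, On a multilinear functional equation,
{\it Mat. Zametki} {\bf 107} (2020), 59--73.

\bibitem{L} M. Laczkovich, A characterization of generalized exponential
polynomials in terms of decomposable functions, {\it Acta Math. Hungar.}
{\bf 158} (2019), 338--351.

\bibitem{La} G. Laumon, Transformation de Fourier g\'en\'eralis\'ee,
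arXiv:alg-geom/9603004.

\bibitem{M} D. Mumford, {\it Abelian Varieties}, Oxford University Press, 1970.

\bibitem{NRS} B. Nagle, V. R\"odl and M. Schacht, The counting lemma for regular
$k$-uniform hypergraphs, {\it Random Structures Algorithms} {\bf 28} (2006),
113--179.

\bibitem{RS} V. R\"odl and J. Skokan, Applications of the regularity lemma for
uniform hypergraphs, {\it Random Structures Algorithms} {\bf 28} (2006),
180--194.

\bibitem{Sh} E. Shulman, Decomposable functions and representations of
topological semigroups, {\it Aequationes Math.} {\bf 79} (2010), 13--21.

\bibitem{T1} T. Tao, A variant of the hypergraph removal lemma,
{\it J. Combin. Theory Ser. A} {\bf 113} (2006), 1257--1280.

\bibitem{T2} T. Tao, A correspondence principle between (hyper)graph theory and
probability theory, and the (hyper)graph removal lemma, {\it J. Anal. Math.}
{\bf 103} (2007), 1--45.

\bibitem{W} A. Weil, On algebraic groups of transformations,
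{\it Amer. J. Math.} {\bf 77} (1955), 355--391.

\end{thebibliography}

\end{document}
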